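\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\no}{\noindent}

\begin{document}
\title{A short proof of a regularity theorem for CR mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of a theorem of Balakumar and Verma on the smoothness of Lipschitz CR
mappings between pseudoconvex hypersurfaces of finite type in $\C^n$. The points of a fibre are
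counted by means of a volume estimate for the graph. The assumptions on $h$-extendibility and on
the Levi rank are not needed, and a variation of the argument applies to continuous CR mappings.
\end{abstract}

\maketitle

\section{Introduction}

\no This note gives a short proof of the following local regularity theorem.

\begin{thm}\label{main}
Let $M$ and $M'$ be $C^\infty$ pseudoconvex real hypersurfaces of finite D'Angelo type in $\C^n$,
let $f : M \to M'$ be a Lipschitz CR mapping and let $p \in M$. Suppose that near $p' = f(p)$ the
hypersurface $M'$ has a $C^\infty$ defining function $r'$ that is plurisubharmonic on the
pseudoconvex side $\{r' < 0\}$. Then $f$ is of class $C^\infty$ near $p$.
\end{thm}

\no Balakumar and Verma \cite[Theorem 1.1]{BV} proved this under two further assumptions, namely
that $M$ is $h$-extendible at $p$ and that the Levi rank of $M'$ at $p'$ is at least $n-2$.
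Lipschitz mappings between convex hypersurfaces of finite type had been treated in \cite{CGS}. For
continuous mappings, smoothness is known when the hypersurfaces are strongly pseudoconvex
\cite{PT}, lie in $\C^2$ \cite{CS}, are decoupled \cite{G} or are real analytic \cite{DP}.

We may assume that $f$ is not constant on any neighbourhood of $p$. Let $D$ and $D'$ be the
pseudoconvex sides of $M$ and $M'$ in small balls $B(p,\ep)$ and $B(p',\ep')$. As in the earlier
work, we start from the standard fact that $f$ extends to a holomorphic mapping
\[
f : D \to D'
\]
which is continuous on $\ov D$, and Lipschitz there if it is Lipschitz on $M$ (the reasons are
recalled in remark \ref{ext}). By a theorem of Bell and Catlin, it is then enough to show that the
fibre of $f$ over $p'$ is finite near $p$.

In \cite{BV} the fibre is controlled by scaling both domains to polynomial models. This calls for
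normal families, stable estimates for the Kobayashi metric, uniform H\"older bounds, the
algebraicity of the limit mapping and Segre varieties. None of these is used here. Taking $p' = 0$,
we look at the graph of $f/t$ for small $t > 0$. One integration by parts shows that on average
this graph is almost vertical. A second one shows that its number of sheets is almost independent
of $t$, so that its volume stays locally bounded as $t \to 0$. Every point of the fibre accounts
for a definite amount of this volume, and hence the fibre is finite.

The reduction to the fibre and the use of the Hopf lemma are as in \cite{BV}. The first
integration by parts is that of Chern, Levine and Nirenberg \cite{CLN}, and the second is in the
spirit of Ahlfors' comparison of mean sheet numbers \cite{A}. Finite type enters the volume
estimate only through Catlin's plurisubharmonic weights. These concern $M$ alone, and they already
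underlie the theorem of Bell and Catlin by way of subelliptic estimates.

If the centre of the dilation is allowed to move along $M'$, the same estimates give a stronger
statement, for which we know of no earlier proof.

\begin{thm}\label{cont}
Every continuous CR mapping between $C^\infty$ pseudoconvex real hypersurfaces of finite D'Angelo
type in $\C^n$ is of class $C^\infty$.
\end{thm}

\no The proof of theorem \ref{main} is complete in section 2. The additions needed for theorem
\ref{cont} are given in section 3.

\section{Proof of theorem \ref{main}}

\no Write $d(z) = {\rm dist}(z, M)$. On $\C^n_z \times \C^n_w$ put
\[
\al = \tfrac12 \ddb |z|^2, \qquad \be = \tfrac12 \ddb |w|^2, \qquad \om = \al + \be .
\]
We use three known results. In the first two, $M$ and $M'$ are $C^\infty$ pseudoconvex
hypersurfaces of finite type in $\C^n$.

\begin{enumerate}
\item[(A)] (Bell and Catlin \cite{BC}.) If $f : M \to M'$ is a continuous CR mapping and
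$f^{-1}(f(p))$ meets some open neighbourhood of $p$ in $M$ in a compact set, then $f$ is
$C^\infty$ near $p$.

\item[(B)] (Catlin \cite[Theorem 9.2]{C}; see also \cite[\S 4]{St}.) If $\ep$ is small, there are
$c, \eta > 0$ such that for every small $\de > 0$ there is a smooth plurisubharmonic function
$\lambda_\de$ on $D$ with $|\lambda_\de| \le 1$ and
\[
\ddb \lambda_\de \ge c\, \de^{-2\eta} \al \quad \text{on } \{z \in D : d(z) < \de\}.
\]

\item[(C)] (Lelong's inequality; see \cite[\S 15]{Chi}.) Let $R, \rho > 0$. If $A$ is a closed
$n$-dimensional complex submanifold of the ellipsoid
$\{R^2|z - z^0|^2 + |w - w^0|^2 < \rho^2\}$ and $(z^0,w^0) \in A$, then
\[
\int_A (R^2 \al + \be)^n \ge (\pi \rho^2)^n .
\]
This is the usual statement for a ball, written in the coordinates $(Rz, w)$.
\end{enumerate}

\subsection{The scaled graphs of $f$}
Choose coordinates in which $p = p' = 0$ and $e = (0, \ldots, 0, 1)$ is the outer unit normal to
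both $D$ and $D'$ at the origin. We may assume that $r'(w) = 2 \Re w_n + O(|w|^2)$. After shrinking
$\ep$ we have
\begin{equation}\label{dist}
-r'(f(z)) \approx d(z), \qquad z \in D.
\end{equation}
The upper bound holds because $f$ is Lipschitz and maps $M$ into $M'$. The lower bound is the Hopf
lemma for the negative plurisubharmonic function $r' \circ f$.

Let $B = B(0,\ep)$ and $H = \{w \in \C^n : \Re w_n < 0\}$. For $t > 0$ consider the
$n$-dimensional complex manifold
\[
\Ga_t = \{ (z,w) \in D \times H : f(z) = tw \},
\]
and for a compact set $K \subset B \times H$ put
\[
V_t(K) = \int_{\Ga_t \cap K} \om^n .
\]
All estimates below are asserted for sufficiently small $t$. The constants, and the meaning of
`sufficiently small', may depend on the compact sets and cut-off functions involved.

If $w$ stays in a compact subset of $H$, then $-r'(tw) \approx t$. Hence \eqref{dist} gives
\begin{equation}\label{strip}
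d(z) \approx t \quad \text{on } \Ga_t \cap K .
\end{equation}
In particular $\Ga_t \cap K$ is compact, so that integration by parts on $\Ga_t$ against a test
function on $B \times H$ produces no boundary terms. Also, $\Ga_t$ lies in the graph of $f/t$ and
$df$ is bounded, which gives the crude estimate
\begin{equation}\label{crude}
V_t(K) \lesssim t^{-2n}.
\end{equation}

Let $s : \Ga_t \to [0,1]$ be the operator norm of the differential of the projection
$\Ga_t \ni (z,w) \mapsto z$, where $\Ga_t$ carries the metric $\om$. Thus $s$ is small where
$\Ga_t$ is almost vertical. Since $s^2$ is the largest eigenvalue of $\al$ with respect to $\om$ on
$\Ga_t$, we have there
\begin{equation}\label{eig}
\al \le s^2 \om, \qquad s^2 \om^n \le n\, \al \wedge \om^{n-1}.
\end{equation}
In the expansion of $(R^2\al + \be)^n$, every term other than $\be^n$ has a factor $\al \le s\om$,
while $0 \le \al, \be \le \om$. Hence, for every $R > 0$,
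\begin{equation}\label{expand}
(R^2 \al + \be)^n \le \be^n + (1 + R^2)^n\, s\, \om^n \quad \text{on } \Ga_t .
\end{equation}

\begin{lem}\label{vert}
Let $K, K' \subset B \times H$ be compact, with $K$ in the interior of $K'$. Then
\[
\int_{\Ga_t \cap K} s\, \om^n \lesssim t^{\eta}\, V_t(K').
\]
\end{lem}

\begin{proof}
Choose a smooth function $\phi \ge 0$ that is supported in $K'$ and equals $1$ on $K$. By
\eqref{strip} there is a constant $C$ such that $d(z) < Ct$ on $\Ga_t \cap K'$. Let
$\lambda = \lambda_{Ct}(z)$ be given by (B). By \eqref{eig} and Stokes' theorem,
\[
t^{-2\eta} \int_{\Ga_t \cap K} s^2 \om^n
\lesssim \int_{\Ga_t} \phi\, \ddb \lambda \wedge \om^{n-1}
= \int_{\Ga_t} \lambda\, \ddb \phi \wedge \om^{n-1}
\lesssim V_t(K').
\]
The last step holds because $|\lambda| \le 1$ and $\pm \ddb \phi \lesssim \om$. The lemma now
follows from the Cauchy--Schwarz inequality and $V_t(K) \le V_t(K')$.
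\end{proof}

\subsection{Boundedness of the volumes}

\begin{prop}\label{vol}
For every compact set $K \subset B \times H$ we have $V_t(K) \lesssim 1$.
\end{prop}

\begin{proof}
Call $k \ge 0$ \emph{admissible} if $V_t(K) \lesssim t^{-k}$ for every compact
$K \subset B \times H$. We show that if $k \ne \eta$ is admissible, then so is
$\max(k - \eta, 0)$. This suffices: by \eqref{crude} we may start from any $k \ge 2n$ that is not
an integer multiple of $\eta$, and we reach $0$ in finitely many steps.

Given $K$, choose non-negative functions $\chi \in C_c^\infty(B)$ and $\psi \in C_c^\infty(H)$ with
$\chi(z) \psi(w) = 1$ on $K$. Let $L = {\rm supp}\, \chi \times {\rm supp}\, \psi$ and
\[
I(t) = \int_{\Ga_t} \chi \psi\, \be^n = \int_D \chi \cdot (f/t)^* (\psi \be^n).
\]
Let $\sigma$ be the contraction of $\psi \be^n$ with the radial vector field that generates the
dilations of $\C^n_w$. Since $\psi \be^n$ has top degree on $\C^n_w$, its Lie derivative along this
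field is $d\sigma$. Therefore
\[
t \frac{\pa}{\pa t}\, (f/t)^* (\psi \be^n) = - d \big( (f/t)^* \sigma \big).
\]
By \eqref{strip}, the forms $\chi \cdot (f/t)^*(\psi \be^n)$ and $\chi \cdot (f/t)^* \sigma$ have
compact support in $D$, locally uniformly in $t$. So we may differentiate under the integral and
integrate by parts to get
\[
t I'(t) = \int_{\Ga_t} d\chi \wedge \sigma .
\]
The form $\sigma$ is bounded and independent of $t$. As $\chi$ depends only on $z$, the restriction
of $d\chi$ to $\Ga_t$ has norm at most a constant times $s$. Lemma \ref{vert} thus yields
\begin{equation}\label{deriv}
|t I'(t)| \lesssim \int_{\Ga_t \cap L} s\, \om^n \lesssim t^{\eta - k}.
\end{equation}
Integrating $I'$ from $t$ to a fixed small $t_0$, we find that $I(t) \lesssim 1 + t^{\eta - k}$.
Finally, by \eqref{expand} with $R = 1$ and lemma \ref{vert} once more,
\[
V_t(K) \le I(t) + 2^n \int_{\Ga_t \cap K} s\, \om^n \lesssim 1 + t^{\eta - k}. \qedhere
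\]
\end{proof}

\subsection{Finiteness of $f^{-1}(0)$}
Let $\Sigma = \{ q \in M \cap B(0, \ep/2) : f(q) = 0 \}$. For $q \in \Sigma$ and small $t$ put
\[
z_t(q) = q - te \in D, \qquad w_t(q) = f(z_t(q))/t .
\]
The Lipschitz condition gives $|w_t(q)| \lesssim 1$. Since $d(z_t(q)) \approx t$, it follows from
\eqref{dist} that
\[
-2 \Re\, (w_t(q))_n = - t^{-1} r'(f(z_t(q))) + O(t) \gtrsim 1 .
\]
These bounds are uniform in $q$. So the points $(z_t(q), w_t(q))$ belong to $\Ga_t$ and lie in a
compact subset of $B \times H$ that depends neither on $q$ nor on $t$. Fix $\rho > 0$ such that the
closed $\rho$-neighbourhood $K$ of this set is still contained in $B \times H$.

Let $q^1, \ldots, q^N$ be distinct points of $\Sigma$, and choose $R \ge 1$ with
$R\, |q^i - q^j| > 2\rho$ for $i \ne j$. The ellipsoids
\[
\big\{ R^2 |z - z_t(q^j)|^2 + |w - w_t(q^j)|^2 < \rho^2 \big\}, \qquad 1 \le j \le N,
\]
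are disjoint and contained in $K$. The manifold $\Ga_t$ is closed in each of them and passes
through their centres. By (C) and \eqref{expand},
\[
N (\pi \rho^2)^n \le \int_{\Ga_t \cap K} (R^2 \al + \be)^n
\le V_t(K) + (1 + R^2)^n \int_{\Ga_t \cap K} s\, \om^n .
\]
The last integral is $O(t^\eta)$ by lemma \ref{vert} and proposition \ref{vol}. Letting $t \to 0$
with $R$ fixed, we obtain
\[
N \le (\pi \rho^2)^{-n} \limsup_{t \to 0} V_t(K) < \infty .
\]
This bound does not depend on the points chosen. Hence $\Sigma$ is finite, and (A) completes the
proof of theorem \ref{main}. \qed

\begin{rem}\label{ext}
We recall why the extension $f : D \to D'$ exists. By \cite{BT} and \cite{Tr}, $f$ is the uniform
limit of polynomial mappings on a small compact neighbourhood of $p$ in $M$, and the polynomial
hull of this neighbourhood contains $\ov D$ if $\ep$ is small. If $f$ is Lipschitz, the first
derivatives of these polynomials are uniformly bounded on the neighbourhood, and hence on $D$. For
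small $\ep'$ the pseudoconvex domain $D'$ is strictly starlike, so $\ov{D'}$ is polynomially convex
and contains $f(D)$. If $f(D)$ met $M'$, the maximum principle for $r' \circ f$ would give
$f(D) \subset M'$. Then $f$ would be constant, because $M'$ contains no complex curves.
\end{rem}

\section{Proof of theorem \ref{cont}}

\no We keep the coordinates and notation of section 2, and again assume that $f$ is not constant
near $p$. Two more known results replace the hypotheses that have been dropped.

First, by Diederich and Fornaess \cite{DF}, the local defining function $r'$ can be chosen so that
$-(-r')^{\ga}$ is plurisubharmonic on $D'$ for some $\ga \in (0,1)$. This function takes the place
of $r'$ in remark \ref{ext} and in the Hopf lemma. (In the remark, its composition with $f$ is seen
to be plurisubharmonic by first contracting $f$ towards the star centre of $D'$.) Second, a
holomorphic mapping $D \to D'$ that is continuous up to $M$ and sends $M$ into $M'$ is H\"older
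continuous on $\ov D$ near $p$. This is a theorem of Sukhov \cite{Su}, and the plurisubharmonic
barriers that it requires exist near points of finite type by \cite{Cho}. After decreasing $\ga$
and $\ep$, we therefore have
\begin{equation}\label{dist2}
d(z)^{1/\ga} \lesssim -r'(f(z)) \lesssim d(z)^{\ga}, \qquad z \in D .
\end{equation}

Replace $H$ by the ball $W = B(-e, 1/2)$. Let $S$ be a compact neighbourhood of $0$ in $M'$, so
small that $-r'(a + tw) \approx t$ for $a \in S$, $w \in W$ and small $t$. For $a \in S$ put
\[
\Ga_{a,t} = \{ (z,w) \in D \times W : f(z) = a + tw \}.
\]
By \eqref{dist2} we have $t^{1/\ga} \lesssim d(z) \lesssim t^{\ga}$ on $\Ga_{a,t}$, uniformly in
$a$. This serves in place of \eqref{strip}. Indeed, the lower bound gives the compactness needed
for both integrations by parts. Together with the Cauchy estimates for $df$, it also gives
\eqref{crude} with $2n(1 + 1/\ga)$ in place of $2n$. The upper bound allows us to take
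$\de = C t^{\ga}$ in (B). Thus the proofs of lemma \ref{vert} and proposition \ref{vol} apply to
$\Ga_{a,t}$, with $f - a$ in place of $f$, with $\ga\eta$ in place of $\eta$, and with constants
independent of $a \in S$.

Fix a non-negative $\psi \in C_c^\infty(W)$ that equals $1$ on $B(-e, 1/4)$. For non-negative
$\chi \in C_c^\infty(B)$ let
\[
I_\chi(a,t) = \int_{\Ga_{a,t}} \chi \psi\, \be^n = \int_D \chi \cdot \big( (f - a)/t \big)^* (\psi \be^n).
\]
This function is continuous on $S \times (0, t_0]$ for some $t_0 > 0$. As $k = 0$ is admissible,
\eqref{deriv} now reads $|\pa I_\chi / \pa t| \lesssim t^{\ga\eta - 1}$. Hence $I_\chi(a,t)$
converges uniformly in $a$ as $t \to 0$, and so $I_\chi$ extends continuously to
$S \times [0, t_0]$.

We claim that $I_\chi(0,0) \ge (\pi/16)^n$ whenever $\chi = 1$ near a point $q \in \Sigma$. Take
points $z^\nu \in D$ converging to $q$. Since $f(z^\nu) \in D'$ tends to $0$, we can write
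$f(z^\nu) = a_\nu - t_\nu e$ for large $\nu$, with $a_\nu \in S$, $t_\nu > 0$ and
$(a_\nu, t_\nu) \to (0,0)$. Thus $(z^\nu, -e) \in \Ga_{a_\nu, t_\nu}$. Fix $R$ so large that
$\chi = 1$ on $B(q, 1/R)$. For large $\nu$ we then have $\chi\psi = 1$ on the ellipsoid
$\{ R^2 |z - z^\nu|^2 + |w + e|^2 < 1/16 \}$. By (C), \eqref{expand}, lemma \ref{vert} and
proposition \ref{vol},
\[
(\pi/16)^n \le I_\chi(a_\nu, t_\nu) + O(t_\nu^{\ga\eta}),
\]
and the claim follows by continuity.

Finally, fix a non-negative $\chi_0 \in C_c^\infty(B)$ that equals $1$ on $B(0, \ep/2)$. Given
distinct points $q^1, \ldots, q^N \in \Sigma$, choose cut-off functions $0 \le \chi_j \le 1$ with
disjoint supports in $B(0, \ep/2)$ and $\chi_j = 1$ near $q^j$. Then
\[
N (\pi/16)^n \le \sum_{j=1}^N I_{\chi_j}(0,0) \le I_{\chi_0}(0,0) < \infty .
\]
So $\Sigma$ is finite, and $f$ is smooth near $p$ by (A). \qed

\end{document}
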